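\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\supp}{\operatorname{supp}}

\title[Teichm\"uller space is nowhere locally convex]{A short proof that bounded realizations of Teichm\"uller space are nowhere locally convex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Liu, Pu and Wang proved that a bounded domain biholomorphic to a Teichm\"uller space of dimension at least two has no locally convex boundary patch that is $C^2$ or is filled by complex hypersurfaces. We replace their case analysis and their construction of attached discs by a midpoint inequality and Stokes' theorem. The argument uses no boundary regularity. It therefore excludes every locally convex boundary point, as conjectured by Gupta and Seshadri.
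\end{abstract}
\maketitle

\section{Introduction}

Let $\T$ be the Teichm\"uller space of surfaces of genus $g$ with $m$ punctures, and assume $n=3g-3+m\ge2$.

\begin{theorem}
Let $D\subset\C^n$ be a bounded domain biholomorphic to $\T$. Then there is no open ball $U$ centered at a point of $\partial D$ such that $D\cap U$ is convex.
\end{theorem}

\subsection*{Previous results}
Kim \cite{Kim} showed that the Bers embedding is not convex. The work of Markovic \cite{Mar} and Gekhtman--Markovic \cite{GM} excludes all globally convex realizations. For closed surfaces, Gupta and Seshadri conjectured the Theorem \cite[Conjecture 2]{GS} and proved it when $D\cap U$ is strictly convex. Liu and Wang \cite{LW} excluded log-type convex points. Pu and Wang \cite[Theorem 1.15]{PW} excluded locally convex peak points.

The strongest local results so far are those of Liu, Pu and Wang \cite[Theorem 1.2, Corollary 1.3, Theorem 1.4]{LPW}. They prove the Theorem under any one of the following assumptions on the patch $M=\partial D\cap U$:
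\begin{itemize}
\item[(a)] every point of $M$ lies on a complex $(n-1)$-manifold in $M$;
\item[(b)] $n=2$;
\item[(c)] $M$ is a $C^2$ hypersurface.
\end{itemize}
They leave the general case open \cite[Problem 1.1]{LPW}.

\subsection*{What is new}
We give one short argument that proves (a), (b), (c) and the general case together.

The proof in \cite{LPW} quotes two facts about $\T$: the rigidity of holomorphic discs \cite{Tan} and the peak-point obstruction \cite{PW}. Its work, in Sections 3--6 there, is to construct a family of discs attached to $M$. That takes a product structure theorem, a case analysis of the Levi form and the shape operator, a partial Legendre transform, a CR conormal manifold and a totally real quotient, Bishop's equation, and the Baouendi--Tr\`eves theorem.

Section~\ref{sec:proof} below replaces all of this, and constructs no attached discs. Lemmas~\ref{lem:J} and~\ref{lem:peak} are versions of the two quoted facts. We derive them from classical results, so that no result of \cite{LPW,PW,Mar,GM} is used. We keep from \cite{LPW} the idea of playing boundary discs against rigidity, and the use of Baire's theorem to make their size uniform.

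The idea is as follows. By rigidity, the derivative of the Bers embedding, times a suitable weight, vanishes along the complex discs in $M$. If these discs were parallel, that would contradict boundary uniqueness for holomorphic functions. In general their direction $b$ is not even known to be continuous. But convexity gives $d(\alpha\cdot b)=b\cdot d\alpha$, where $\alpha$ is the conormal of a transverse slice. This identity lets us treat $b$ in a Cauchy--Fantappi\`e integral as if it were holomorphic.

\section{Classical facts}

We identify $D$ with $\T$. We write $\Delta$ for the unit disc and $\xi\cdot\zeta=\sum_j\xi_j\zeta_j$. A \emph{disc centered at $z$} is a set $z+\overline\Delta v$ with $v\neq0$. We use one fact about convex sets.

\begin{itemize}
\item[(P)] Let $K\subset\C^q$ be compact and convex, with interior $K^\circ\ne\emptyset$, and let $p\in\partial K$. If $K$ contains no disc centered at $p$, then $K$ has a \emph{peak function} at $p$: a continuous $h:K\to\C$, holomorphic on $K^\circ$, with $h(p)=1$ and $|h|<1$ elsewhere (Sibony \cite{Sib}; see \cite[Theorem 6]{NP}).
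\end{itemize}

We use four facts about $\T$.

\begin{itemize}
\item[(T1)] The Kobayashi distance equals the Teichm\"uller distance $d_\T$, and its closed balls are compact \cite{Roy,EK}.
\item[(T2)] The group $\Aut(\T)$ of biholomorphisms is countable \cite{Roy,EK}.
\item[(T3)] Every bounded $\Aut(\T)$-invariant plurisubharmonic function on $\T$ is constant.
\item[(T4)] Let $\beta:\T\to\C^n$ be the Bers embedding, a biholomorphism onto a bounded domain. There are entire functions $H_1,H_2,\dots$ without zeros in $\beta(\T)$ that have the following property. If $\beta(x_j)\to\varphi\in\partial\beta(\T)$, no $H_i$ vanishes at $\varphi$, and $d_\T(x_j,x_j')$ is bounded, then $\beta(x_j')\to\varphi$.
\end{itemize}

For (T3), the function descends to moduli space and extends plurisubharmonically across the boundary divisor of the Deligne--Mumford compactification. This is a compact connected complex orbifold \cite{HK}, so the maximum principle applies.

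Fact (T4) is the usual source of disc rigidity, and we recall why it holds. Each $\varphi\in\overline{\beta(\T)}$ is the Schwarzian of a univalent map $W_\varphi(\zeta)=\zeta+O(1/\zeta)$ of the exterior disc. This map conjugates a fixed Fuchsian group $\Gamma$ to a Kleinian group $\Gamma_\varphi$. The $H_i$ are the functions $\operatorname{tr}^2-4$ of the holonomy images of the hyperbolic elements of $\Gamma$. If none vanishes at a boundary point $\varphi$, then the image of $W_\varphi$ is the whole domain of discontinuity of $\Gamma_\varphi$ \cite{Bers,Mas}. Let $\varphi'$ be a limit point of $\beta(x_j')$. Compactness of normalized uniformly quasiconformal maps gives a quasiconformal conjugacy $f$ from $\Gamma_\varphi$ to $\Gamma_{\varphi'}$ with $f\circ W_\varphi=W_{\varphi'}$. It is conformal off the limit set, hence M\"obius by Sullivan's theorem \cite{Sul}. Thus $\varphi'=\varphi$.

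\begin{lemma}\label{lem:J}
There is a holomorphic map $J:D\to GL_n(\C)$ such that, over all discs $z+\overline\Delta v\subset D$, the vectors $J(z)v$ are bounded and tend uniformly to $0$ as $z\to\partial D$.
\end{lemma}

\begin{proof}
Scale each $H_i$ so that $|H_i|\le1$ on $\beta(D)$. Since $D$ is simply connected, $H_i\circ\beta$ has a holomorphic logarithm. Choose $\varepsilon_i>0$ so small that the series in
\[
\psi=\exp\sum_i\varepsilon_i\log(H_i\circ\beta)
\]
converges locally uniformly. Then $0<|\psi|\le|H_i\circ\beta|^{\varepsilon_i}\le 1$ for each $i$. Put $J=\psi\,d\beta$. By Cauchy's estimate, $d\beta_z(v)$ is bounded, and hence so is $J(z)v$.

Now take discs $z_j+\overline\Delta v_j\subset D$ with $z_j\to\partial D$. Passing to a subsequence, we may assume $\beta(z_j)\to\varphi\in\partial\beta(D)$. If some $H_i(\varphi)=0$, then $\psi(z_j)\to0$. Otherwise, by (T1) and (T4), the uniformly bounded maps $s\mapsto\beta(z_j+sv_j)$ converge on $\Delta$ to the constant $\varphi$, so $d\beta_{z_j}(v_j)\to0$. In both cases $J(z_j)v_j\to0$.
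\end{proof}

From now on, suppose that the Theorem fails. Thus $\Omega=D\cap U$ is convex, and $M=\partial D\cap U=\partial\Omega\cap U$ is nonempty. Call $p\in M$ \emph{regular} if $\Omega$ has only one supporting real hyperplane at $p$. The non-regular points form an $F_\sigma$ set of surface measure zero, hence a meagre subset of $M$.

\section{The peak-point obstruction}

For closed surfaces, the next lemma is essentially contained in \cite[Theorem 1.15]{PW}. Its proof is the rescaling argument of \cite{Fr,Kim,GS}. For the first half, compare also \cite[Lemma 6.3]{KLW}.

\begin{lemma}\label{lem:peak}
$\overline\Omega$ has no peak function at a regular point $p\in M$.
\end{lemma}

\begin{proof}
Suppose that $h$ is one.

\emph{An orbit converges to $p$.} For $c<1$ close to $1$, the function $u=\max(|h|-c,0)$ vanishes near $\partial U$. So it extends by zero to a plurisubharmonic function on $D$. By (T3), the upper semicontinuous regularization of $\sup_{\gamma\in\Aut(D)}u\circ\gamma$ is a positive constant. Hence this supremum does not vanish identically on a fixed ball $B\Subset D$. Letting $c\to1$, we find $x_j\in B$ and $\gamma_j\in\Aut(D)$ with $\gamma_j(x_j)\to p$.

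Pass to a subsequence so that $x_j\to x$ and $\gamma_j$ converges locally uniformly to a map $\gamma$. Near $x$, the function $h\circ\gamma=\lim h\circ\gamma_j$ is holomorphic, and it equals $1$ at $x$. By the maximum principle $\gamma\equiv p$ near $x$, hence on $D$. In particular, $\gamma_j$ maps any given compact subset of $D$ into $\Omega$ for large $j$.

\emph{Rescaling.} Let $\mathcal L$ be the set of complex affine functions $\ell$ with $\|d\ell\|=1$ and $\inf_\Omega\Rea\ell=0$. Then $\delta=\min_{\ell\in\mathcal L}\Rea\ell$ is the signed distance to $\partial\Omega$. Let $\nu$ be the inner unit normal at $p$. Since $p$ is regular, any $\ell$ attaining the minimum at $z$ satisfies $d\ell(\nu)\to1$ as $z\to p$. Applying this at the point $z+is\nu$, with $s$ real, gives
\begin{equation}\label{eq:tangent}
\delta(z+is\nu)\ge\delta(z)-o(|s|)\qquad\text{as }(z,s)\to(p,0).
\end{equation}

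Put $\delta_j=\delta(\gamma_j(x))$, and choose $\ell_j\in\mathcal L$ with $\ell_j(\gamma_j(x))=\delta_j$. The functions $\ell_j\circ\gamma_j/\delta_j$ equal $1$ at $x$ and eventually have positive real part on each compact set. So a subsequence converges to a holomorphic function $F$ on $D$. Harnack's inequality, applied to all $\Rea\ell\circ\gamma_j$ with $\ell\in\mathcal L$, shows that on each compact subset of $D$ we have $\delta\circ\gamma_j\ge \varepsilon\delta_j$ for some $\varepsilon>0$ and all large $j$.

Fix $t\in\R$ and let $z$ range over such a compact set. By \eqref{eq:tangent}, for large $j$ we have $\delta\ge\varepsilon\delta_j/2$ on the segment from $\gamma_j(z)$ to $\gamma_j(z)+it\delta_j\nu$. Therefore
\[
A_j^t(z)=\gamma_j^{-1}\bigl(\gamma_j(z)+it\delta_j\nu\bigr)
\]
is defined, and $d_\T(z,A^t_j(z))\le2|t|/\varepsilon$. By (T1) and Montel's theorem, $A_j^{t}$ and $A_j^{-t}$ converge along a subsequence to mutually inverse holomorphic maps $A^{\pm t}:D\to D$. Since $d\ell_j(\nu)\to1$, we have $F\circ A^t=F+it$. So the automorphisms $A^t$, $t\in\R$, are distinct, contradicting (T2).
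\end{proof}

\section{Proof of the Theorem}\label{sec:proof}

\subsection*{Step 1: a slice transverse to the discs}

A \emph{$k$-ball at $z$} is a closed ball of positive radius, centered at $z$ in a complex affine $k$-plane, and contained in $\overline\Omega$. Let $M(k,r)$ be the set of $z\in M$ at which there is a $k$-ball of radius $r$. It is closed in $M$, by compactness of the Grassmannian, and $M(0,r)=M$.

Take $k$ maximal such that some $M(k,r)$ has nonempty interior in $M$. The sets $M(k+1,1/j)$ are then nowhere dense. By Baire's theorem, the interior of $M(k,r)$ contains a regular point $p$ at which there is no $(k+1)$-ball. Let $E$ be the linear subspace parallel to a $k$-ball at $p$. Every disc in $\overline\Omega$ centered at $p$ is parallel to $E$, since otherwise convexity would give a $(k+1)$-ball at $p$. By (P) and Lemma~\ref{lem:peak}, $k\ge1$.

Translate so that $0\in\Omega$. The plane $p+E$ lies in a supporting hyperplane, so $p\notin E$. Choose a complex subspace $L\ni p$ with $\C^n=L\oplus E$, identify $L$ unitarily with $\C^q$, and put
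\[
K=\overline\Omega\cap L .
\]
The interior $K^\circ$ of $K$ in $L$ is $\Omega\cap L$, and it contains $0$. No disc in $K$ is centered at $p$, so by (P), $K$ has a peak function $h$ at $p$.

As $z\to p$ in $M$, the directions of the $k$-balls of radius $r$ at $z$ tend to $E$, because any limit of such balls is a $k$-ball at $p$. Fix $e\in E$ with $0<|e|<r$. For each $z$ in some open neighborhood $V$ of $p$ in $\partial K$, we can therefore choose a vector
\begin{equation}\label{eq:discs}
v=e+b,\quad b=b(z)\in L,\qquad\text{with}\quad z+\overline\Delta v\subset\overline\Omega .
\end{equation}
The function $b$ is bounded. We assume nothing about its regularity.

\subsection*{Step 2: the midpoint inequality}

Let $S$ be the unit sphere of $\C^q$. For $\sigma\in S$, let $x$ be the point of the ray $\R_+\sigma$ at distance $1$ from $K$. Let $z\in\partial K$ be the point of $K$ nearest to $x$, and put $\alpha=\overline{x-z}$. Radial parametrizations of convex hypersurfaces are Lipschitz, and so are nearest-point projections onto convex sets. Hence $z$ and $\alpha$ are Lipschitz functions of $\sigma$. They satisfy
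\begin{equation}\label{eq:support}
|\alpha|=1,\qquad \Rea\alpha\cdot(\zeta-z)\le0\quad\text{for all }\zeta\in K.
\end{equation}
We regard $b$ and $v$ as functions on the open set $S_0=\{\sigma:z(\sigma)\in V\}$.

Let $(z,\alpha,b)$ and $(z',\alpha',b')$ correspond to $\sigma,\sigma'\in S_0$. For $|s|\le1$, the midpoint of $z+s(e+b)$ and $z'-s(e+b')$ is
\[
\tfrac12(z+z')+\tfrac s2(b-b')\in K .
\]
Insert it in \eqref{eq:support} at $\sigma'$ and maximize over $s$. Then use \eqref{eq:support} at $\sigma$. We get
\[
|\alpha'\cdot(b'-b)|\le\Rea\alpha'\cdot(z'-z)\le\Rea(\alpha'-\alpha)\cdot(z'-z)\le C|\sigma'-\sigma|^2 .
\]
That is, $\alpha'\cdot b'-\alpha\cdot b=(\alpha'-\alpha)\cdot b+O(|\sigma'-\sigma|^2)$. Hence $\alpha\cdot b$ is Lipschitz on $S_0$, and at every point where $\alpha$ is differentiable,
\begin{equation}\label{eq:key}
d(\alpha\cdot b)=b\cdot d\alpha .
\end{equation}

\subsection*{Step 3: a closed form}

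Let $0<\tau<1$ and $y\in\tau K^\circ$. For $(\sigma,t)\in S\times[\tau,1]$ put
\[
w=tz,\qquad \eta=\frac{\alpha}{\alpha\cdot(w-y)},\qquad\Theta=\omega'(\eta)\wedge\omega(w),
\]
where, as usual,
\[
\omega(\xi)=d\xi_1\wedge\dots\wedge d\xi_q,\qquad
\omega'(\xi)=\sum_{j=1}^q(-1)^{j-1}\xi_j\bigwedge_{i\ne j}d\xi_i .
\]
By \eqref{eq:support}, $\Rea\alpha\cdot(w-y)$ is at least the distance from $y$ to $\partial(\tau K)$. So $\eta$ is Lipschitz and $\Theta$ has bounded coefficients.

The vector $x-z$ has positive real inner product with both $w-y$ and $\sigma$. So $w$, restricted to $S\times\{\tau\}$, has degree one about $y$. The Cauchy--Fantappi\`e formula \cite{Ler} gives, for $A$ holomorphic on $K^\circ$,
\begin{equation}\label{eq:CF}
\int_{S\times\{\tau\}}A(w)\,\Theta=\pm\frac{(2\pi i)^q}{(q-1)!}\,A(y).
\end{equation}
Lipschitz regularity suffices here. The integrand is a closed form on the hypersurface $\{\eta\cdot(w-y)=1\}$ of $K^\circ\times\C^q$, and in that hypersurface our cycle is homotopic to the Bochner--Martinelli cycle over a small sphere about $y$.

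\begin{lemma}\label{lem:closed}
Let $f=A(w)+\sum_jB_j(w)b_j$, where $A$ and the $B_j$ are holomorphic on $K^\circ$. Then $f\Theta$ is closed on $S_0\times[\tau,1)$. Precisely, it agrees almost everywhere with the pullback, by a Lipschitz map, of a smooth form whose differential pulls back to zero.
\end{lemma}

\begin{proof}
Since $\eta$ is $\alpha$ times a Lipschitz scalar function, $u=\eta\cdot b$ is Lipschitz, and \eqref{eq:key} gives
\[
(u,du)=\sum_i b_i\,(\eta_i,d\eta_i)
\]
for almost every $\sigma$ and every $t$. Let $\eta^{(j)}$ be $\eta$ with its $j$th entry replaced by $u$. Both $\omega'(\eta)$ and $\omega(\eta)$ are multilinear and alternating in the pairs $(\eta_i,d\eta_i)$. Therefore
\[
\omega'(\eta^{(j)})=b_j\,\omega'(\eta),\qquad\omega(\eta^{(j)})=b_j\,\omega(\eta).
\]
Thus $f\Theta$ is the pullback by $(w,\eta,u)$ of the smooth form
\[
\Bigl(A(w)\,\omega'(\eta)+\sum_jB_j(w)\,\omega'(\eta^{(j)})\Bigr)\wedge\omega(w).
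\]
Since $d\omega'=q\,\omega$ and $A,B_j$ are holomorphic, its differential pulls back to $qf\,\omega(\eta)\wedge\omega(w)$. This vanishes, because differentiating $\eta\cdot(w-y)=1$ gives a nontrivial linear relation among the $d\eta_i$ and $dw_i$.
\end{proof}

In particular $f\Theta$ is measurable. Stokes' theorem applies to it, as one sees by mollifying the Lipschitz map in $\sigma$.

\subsection*{Step 4: the contradiction}

Let $\chi:S\to[0,1]$ be smooth, supported in $S_0$, and equal to $1$ near the compact set $\{\sigma:z(\sigma)=p\}$. The set
\[
X=\{tz(\sigma):0\le t<1,\ \sigma\in\supp(1-\chi)\}
\]
does not have $p$ in its closure, so $|h|\le\theta$ on $X$ for some $\theta\in(0,1)$. Fix $\tau<1$ so close to $1$ that
\[
\mu:=\max_{\tau K}|h|>\theta .
\]
Let $y\in\tau K^\circ$ be arbitrary. Constants written $C_y$ may depend on $y$.

Let $Q$ be a bounded holomorphic row vector on $K^\circ$. Lemma~\ref{lem:closed} applies to $f=Q(w)J(w)v$. So for $\tau<t<1$, Stokes' theorem gives
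\[
\int_{S\times\{t\}}\chi f\Theta-\int_{S\times\{\tau\}}\chi f\Theta=\pm\int_{S\times[\tau,t]}d\chi\wedge f\Theta .
\]
By \eqref{eq:discs} and $0\in\Omega$, the disc $tz+\overline\Delta\,tv$ lies in $D$. By Lemma~\ref{lem:J}, $J(w)v$ is bounded and tends uniformly to $0$ as $t\to1$. Hence the first integral tends to $0$. Since $w\in X$ wherever $d\chi\ne0$, we obtain
\begin{equation}\label{eq:small}
\Bigl|\int_{S\times\{\tau\}}\chi\,Q(w)J(w)v\;\Theta\Bigr|\le C_y\sup_X|Q| .
\end{equation}

Let $\ell$ be a linear functional on $\C^n$ with $\ell|_L=0$ and $\ell(e)=1$. The row vector $P=\ell J^{-1}$ is holomorphic on $K^\circ$ and satisfies $P(w)J(w)v=1$. It may be unbounded, so we approximate it in the manner of Bernstein and Walsh. There are constants $0<\rho<1<R$ and holomorphic row vectors $P_N$ on $K^\circ$, $N\ge1$, with
\begin{equation}\label{eq:BW}
|P-P_N|\le C\rho^N\ \text{on }\tau K,\qquad |P_N|\le CR^N\ \text{on }K^\circ .
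\end{equation}
Indeed, let $\phi$ map $\Delta$ conformally onto a thin neighborhood of $[0,1]$, with $\phi(0)=0$ and $\rho:=\phi^{-1}(1)>0$. Expand $P(\phi(s)w)=\sum_jc_j(w)s^j$. The left side is bounded for $s\in\Delta$, $w\in\tau K$. For a large $R\ge2$, it is also bounded for $|s|\le1/R$, $w\in K$. Cauchy's estimates give $|c_j|\le C$ on $\tau K$ and $|c_j|\le CR^j$ on $K$. So $P_N=\sum_{j<N}c_j\rho^j$ satisfies \eqref{eq:BW}.

Choose a positive integer $a$ with $\theta^aR\le\mu^a\rho$. None of $\rho$, $R$, $a$ depends on $y$. Multiply the identity
\[
1=\chi\,P_NJv+\chi\,(P-P_N)Jv+(1-\chi)
\]
by $h(w)^{aN}\Theta$ and integrate over $S\times\{\tau\}$. Use \eqref{eq:CF} on the left. For the three terms on the right use, in order, \eqref{eq:small} with $Q=h^{aN}P_N$, then \eqref{eq:BW}, then the bound $|h|\le\theta$ on $X$. This gives, for every $N$,
\[
|h(y)|^{aN}\le C_y\bigl(\theta^{aN}R^N+\mu^{aN}\rho^N+\theta^{aN}\bigr)\le3C_y\,(\mu^a\rho)^N .
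\]
Take $N$th roots and let $N\to\infty$. We find $|h(y)|^a\le\rho\mu^a$ for every $y\in\tau K^\circ$. Taking the supremum over $y$ gives $\mu^a\le\rho\mu^a$. This is impossible, since $\mu>0$ and $\rho<1$. The Theorem is proved. \qed

\end{document}
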